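\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\eps}{\varepsilon}

\title{\bf Smith's conjecture on longest cycles holds\\ up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smith conjectured that two longest cycles in a $k$-connected graph have at least $k$ common vertices. The best general lower bound in the literature is $k/600$. We show that there is an absolute constant $\alpha$ such that they always have at least $k-\alpha$ common vertices. The same bound follows for longest paths.
\end{abstract}

\section{Introduction}

High connectivity forces the longest cycles of a graph to overlap. The following conjecture, recorded by Gr\"otschel \cite{Gro}, predicts by how much.

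\begin{conjecture}[Smith, 1984]\label{smith}
For $k\ge2$, any two longest cycles of a $k$-connected graph have at least $k$ vertices in common.
\end{conjecture}

The graph $K_{k,2k}$ shows that this would be best possible. The conjecture is known for $k\le8$ \cite{Gro,SteTho}, and for graphs with at most $9k-30$ vertices \cite{Gut}. In general, Chen, Faudree and Gould \cite{CFG} found $\Omega(k^{3/5})$ common vertices. The exponent was raised to $5/8$ in \cite{GLSTY}, to $2/3$ in \cite{MaZha} and to $8/11$ in \cite{Che}. Recently Ma, Ning and Zhao \cite{MNZ} obtained the first linear bound, $k/600$.

The conjecture has also prompted work on matroids. McGuinness \cite{Mcg} showed that two highly linked skew circuits of a binary matroid cannot both have size close to the circumference. Here we return to the problem that motivated his work.

\begin{theorem}\label{main}
There is an absolute constant $\alpha$ such that, for all $k\ge2$, any two longest cycles of a $k$-connected graph have at least $k-\alpha$ vertices in common.
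\end{theorem}

The constant given by the proof is very large and we do not compute it. We do not prove Conjecture \ref{smith} itself.

Hippchen \cite{Hip} made the analogous conjecture for longest paths. Adding a vertex adjacent to all others, as in \cite{GutVal}, gives part i) below. Part ii) is Theorem \ref{main} in the language of \cite{Mcg}.

\begin{corollary}
Let $G$ be $k$-connected, where $k\ge2$.
\begin{itemize}
\item[i)] Any two longest paths of $G$ have at least $k-\alpha$ common vertices.
\item[ii)] Any two largest circuits $C_1,C_2$ of the cycle matroid of $G$ satisfy $r(C_1)+r(C_2)-r(C_1\cup C_2)\ge k-\alpha-1$.
\end{itemize}
\end{corollary}

\subsection{Notation}

For a path or cycle $X$, we write $|X|$ for its number of vertices. Its {\bf length} is its number of edges. For a path $X$ we put $\|X\|=|X|+1$, which is the length of $X$ with an edge attached at each end. Distance along $X$ is denoted by $d_X$, and $X[u,v]$ is the subpath between $u$ and $v$. An {\bf interval} of a cycle is a subpath. An $A$--$B$ path joins $A$ to $B$ and has no interior vertex in $A\cup B$.

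A {\bf weak fan} from $u$ to a set $T\not\ni u$ is a set of internally disjoint $u$--$T$ paths. It is a {\bf fan} if the ends in $T$, called its {\bf feet}, are distinct. A $k$-fan has $k$ paths.

In Sections \ref{sec-feet}--\ref{sec-end}, $G$ is $k$-connected and $C$ is an oriented longest cycle which is not Hamiltonian. We put
$$c=|C|,\qquad \ell=c/k.$$
By Dirac's theorem \cite{Dir}, $\ell\ge2$. Every vertex outside $C$ has a $k$-fan to $C$. We take $k$ to be large in terms of all constants that are chosen.

\section{An overview of the proof}

The model example consists of $k$ vertices joined to many disjoint cliques of order $\ell-1$. We show that a counterexample to Theorem \ref{main} must resemble it closely enough to contain a cycle longer than $c$.

The starting point is that of \cite{MNZ}: the parts of a second longest cycle $D$ which lie outside $C$ are compared with the spacing of their attachments on $C$. Bondy and Locke \cite{BonLoc} showed that a path in a $3$-connected graph shares $2/5$ of its edges with some cycle, and Locke \cite{Loc} obtained the ratio $(2k-4)/(3k-4)$ for $k$-connected graphs. A local version with ratio $1/6$ is used in \cite{MNZ}. We need a local version with ratio close to $1$, and prove it in Section \ref{sec-move}.

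Sections \ref{sec-feet}--\ref{sec-exch} show that among many disjoint paths outside $C$, each of length at least $0.9\ell$, nearly all have length about $\ell$ or less. Moreover, those of length about $\ell$ attach to $C$ at about $k$ evenly spaced vertices. It follows that $C$ and $D$ meet in a set $W$ of at least $k-o(k)$ vertices.

In Section \ref{sec-end} we remove the error term. If $k-|W|$ is large, then nearly every part of $D-W$ has a usable attachment outside $W$. There is room for only $o(k)$ such vertices, so two parts share one. This lets us lengthen $D$.

\section{Moving the end of a path}\label{sec-move}

\begin{theorem}\label{move}
For every $\eps>0$ there is an integer $K(\eps)$ with the following property. Let $P$ be a path with ends $s$ and $x$ and nonnegative vertex weights $w$. Let $T$ be disjoint from $P$, and let $\Phi$ be a weak fan of $K(\eps)$ paths from $x$ to $T$. Then $P\cup\Phi$ contains an $s$--$T$ path of weight at least $(1-\eps)w(P)$.
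\end{theorem}

Vertices outside $P$ have weight zero. We shall use two consequences.

\begin{corollary}\label{cor-move}
Let $P$ be as above.
\begin{itemize}
\item[i)] Let $\Phi$ be a fan from $x$ to a set $T$ disjoint from $P$. All but at most $K(\eps)$ of its feet are ends of $s$--$T$ paths in $P\cup\Phi$ of weight at least $(1-\eps)w(P)$.
\item[ii)] If $s\ne x$ are joined by $K(\eps)+1$ internally disjoint paths, then some cycle has weight at least $(1-\eps)w(P)$.
\end{itemize}
\end{corollary}

\begin{proof}
For i), apply the theorem to the paths with exceptional feet. For ii), take $K(\eps)$ of the paths which avoid the edge of $P$ at $s$, and redirect their last edges to a new copy of $s$.
\end{proof}

In proving Theorem \ref{move}, we may assume that $w(P)=1$, that $\eps\le1/4$, and that every path of $\Phi$ meets $P-x$. Discard the at most two paths of $\Phi$ which contain $s$ or the neighbour of $x$ on $P$. Identify $T$ to a vertex $t$, and suppress the other vertices of $\Phi$ outside $P$. Parallel edges may arise and do no harm. In this section $G$ denotes the resulting graph $P\cup\Phi$.

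Deleting $x$ and $t$ from the paths of $\Phi$ leaves disjoint paths, which we call {\bf threads} and orient away from $x$. Move the weight of each vertex to an incident edge of $P$. It suffices to find, given enough threads, an $s$--$t$ path whose edges have weight at least $1-5\eps$.

\subsection{When the threads lie in a small set}

The first lemma uses the rotations of P\'osa \cite{Pos}.

\begin{lemma}\label{rotate}
Let $U\subseteq V(P)-\{s,x\}$, and suppose that the subgraph $P[U]$ of $P$ induced by $U$ has $q$ components. If $U$ contains more than $2q$ threads, then some $s$--$t$ path contains every edge of $P$ outside $P[U]$.
\end{lemma}

\begin{proof}
We maintain a subpath $M_i$ of the $i$th component, initially the whole component. Let $R$ consist of $x$ and the vertices of $U$ in no $M_i$. We require that each $y\in R$ is joined to $s$ by a path in $G-t$ containing every $M_i$ and every edge of $P$ outside $P[U]$.

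Suppose that $y\in R$ is adjacent to an interior vertex $v$ of some $M_i$. Let $v'$ follow $v$ on the path from $s$ to $y$. Replacing $vv'$ by $vy$ gives a path whose final part is the component $M'$ of $M_i-v$ containing $v'$. We can stop this path at any vertex of $M'$. So we may replace $M_i$ by $M_i-V(M')$.

When no such step is possible, take a thread avoiding the ends of all the $M_i$. Its first vertex is adjacent to $x$, so by induction all its vertices lie in $R$. Its last vertex is adjacent to $t$.
\end{proof}

\subsection{Two paths that travel together}

\begin{lemma}\label{pair}
For every $\eps>0$ there is an integer $b$ with the following property. Let $\Gamma$ be an acyclic digraph which is the union of $b$ directed paths from $v$ to $u$, not necessarily distinct, called routes. Give its arcs nonnegative weights of total at most $1$. Then $\Gamma$ has two directed paths from $v$ to $u$ such that
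\begin{itemize}
\item[i)] every arc on both paths lies on at least two routes, and
\item[ii)] the arcs on exactly one of the paths have total weight at most $\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $1/\eps$ is an integer. Put $\delta_0=1$ and $\delta_{i+1}=\eps\delta_i^2/32$. Choose $b$ so that $\delta_ib/4$ is an integer and $\delta_i^2b\ge8$ for all $i\le2/\eps$.

The {\bf load} of a vertex or arc is the number of routes containing it. For some $i<2/\eps$, the arcs with load strictly between $\nu=\delta_{i+1}b$ and $\mu=\delta_ib$ have total weight at most $\eps/2$. Reset their weights to zero. Call a vertex or arc {\bf heavy} if its load is at least $\mu$, and fix a topological order of $\Gamma$.

We build the two paths in steps. Each step starts and ends with both paths at the same heavy vertex. Suppose they are at $y\ne u$. If a heavy arc leaves $y$, both use it.

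Otherwise choose $\mu$ routes through $y$. Scan the later heavy vertices in order. At each, pair off as many as possible of the chosen routes which contain it and are still unpaired. Stop as soon as there are $\mu/4$ pairs, say at $y^*$. This happens at $u$ at the latest.

Consider the $\mu/2$ subpaths which follow the paired routes from $y$ to the vertices where they were paired. A heavy arc lies on at most one of them, since at most one route left its tail unpaired. Any other arc of positive weight lies on at most $\nu$ of them. Let $w_y$ be the weight of the arcs with tail in $[y,y^*)$. Then the two subpaths of some pair have total weight at most $4\nu w_y/\mu$. We extend our paths along them. Clearly i) holds.

We claim that a vertex $z$ lies in fewer than $r=4/\delta_i$ of the ranges $[y,y^*)$ that arise. Suppose it lies in those of $y_1<\dots<y_r$. Let $\mathcal R_j$ be the set of routes chosen at $y_j$ which are unpaired once the scan has passed $z$. Then $|\mathcal R_j|>\mu/2$. If $j<j'$, then all routes of $\mathcal R_{j'}$ contain $y_{j'}$, but at most one route of $\mathcal R_j$ does. Since $r\le\mu/2$, the union of the $\mathcal R_j$ has more than $r\mu/2-\binom r2\ge r\mu/4=b$ members, which is impossible.

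So the steps of the second kind have total weight at most $4\nu r/\mu=\eps/2$. This gives ii).
\end{proof}

\subsection{Folding the path}

Fix an integer $p\ge2$. An {\bf $i$-fold} is a subgraph $F$ of $G-t$ which is a disjoint union of an $x$--$s$ path and some cycles. It carries an acyclic orientation whose sources are $x,v_1,\dots,v_i$ and whose sinks are $s,u_1,\dots,u_i$. In addition, each $j\le i$ is assigned its own set of $p+1$ {\bf retired} threads, so that the following hold.
\begin{itemize}
\item[F1)] A directed path $J_j$ of $F$ starting at $v_j$ meets $p$ of these threads, and $v_j$ is the first vertex in $F$ of one of the $p$.
\item[F2)] The vertex $u_j$ is the last vertex in $F$ of the other thread.
\item[F3)] Every unretired thread avoids $J_j$ and $u_j$.
\end{itemize}
The $2i+1$ maximal directed paths of $F$ are its {\bf passes}.

\begin{lemma}\label{fold}
For all $\eps\le1/4$, $h$ and $p$ there is an integer $n$ such that, if there are $n$ threads, then there is an $h$-fold of weight at least $1-2\eps$.
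\end{lemma}

\begin{proof}
For each thread, add weight $1/n$ to an edge of $P$ at its first vertex. The total weight is now $2$. The path $P$, directed from $x$ to $s$, is a $0$-fold. For $i<h$, we turn an $i$-fold $F$ into an $(i+1)$-fold while losing weight at most $2\eps/h$. The total loss is then at most $1/2$, so at least $n/2$ threads meet $F$ at every stage. Let $b$ be given by Lemma \ref{pair} for $\eps/h$.

{\it The new source and sink.} If $n$ is large, there are passes $R,R'$ and a class of at least $p+b+2h+2$ unretired threads whose first vertices in $F$ lie on $R$ and whose last vertices in $F$ lie on $R'$. Let $v$ be the latest of these first vertices on $R$. Let $J$ be the shortest part of $R$ ending at $v$ which meets $p$ unretired threads, and retire those threads. Among the rest of the class, retire the thread whose last vertex $u$ in $F$ is earliest on $R'$.

Call the remaining threads of the class {\bf active}. Each first meets $F$ on $R$ before $J$, and last meets $F$ on $R'$ after $u$. A {\bf wire} is a nontrivial subpath of an active thread with both ends in $F$, and with no edge or interior vertex in $F$.

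{\it A flow from $v$ to $u$.} Take disjoint copies of the passes. Replace each vertex $y$ on them which lies on an active thread by an arc $y^-y^+$. Call all arcs of the resulting paths {\bf forward}, and their reverses {\bf backward}. Represent a wire from $y$ to $z$ by an arc $y^+z^-$. Form a network from the backward arcs, with unlimited capacity, and the wires, with capacity one.

Let $S$ be a set containing $v$ but not $u$, which no backward arc leaves. It meets each pass in an initial part. Every active thread starts in $S$ and finishes outside $S$. It leaves $S$ by a wire unless it contains the last vertex of one of these $2i+1$ initial parts. So at least $b$ wires leave $S$. Hence the network has $b$ directed paths from $v$ to $u$ with no wire in common. Choose these routes to use as few wires as possible. Then:
\begin{quote}
$(*)$ No directed cycle made of forward arcs and arcs of routes contains a wire.
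\end{quote}
Indeed, given such a cycle, subtract one unit of flow from each of its route arcs, and add one unit to the reverse of each of its forward arcs. This gives a flow of value $b$ using fewer wires.

By $(*)$ the union of the routes is acyclic. Give each backward arc the weight of the corresponding edge of $F$, if there is one, and give other arcs weight zero. Let $A$ and $B$ be the paths from Lemma \ref{pair}. They share no wire.

{\it The new fold.} Keep, delete or reverse each forward arc according as its reverse lies on none, one or both of $A$ and $B$. Add the wires of $A$ and $B$. The deleted arcs have weight at most $2\eps/h$.

This operation adds two units of flow from $v$ to $u$ to the unit flows along the passes. Each vertex is incident with at most two forward arcs and one wire. So every vertex, other than $v$, $u$ and the ends of passes, is now isolated or has one entering and one leaving arc. Both $A$ and $B$ begin by traversing $J$ backward, and both enter $u$ by a backward arc. Thus $v$ becomes a source, from which the reverse of $J$ starts, and $u$ becomes a sink. No route uses an arc of an old $J_j$ or an arc at an end of a pass, so these are unchanged.

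Suppose that $y^-y^+$ is deleted but neither end is isolated. One of $A,B$ uses the backward arc $y^+y^-$, so the other uses the wires at both $y^-$ and $y^+$. Its subpath between these vertices, together with the forward or the backward arc, contradicts $(*)$.

We may therefore delete isolated vertices, undo the splitting of vertices, and replace wires by the paths they represent. The result is a subgraph of $G-t$ in which $x$ and $s$ have degree one and all other vertices have degree two. It is acyclic by $(*)$. Its new vertices lie on active threads, so F1)--F3) hold with $v_{i+1}=v$ and $u_{i+1}=u$.
\end{proof}

\subsection{Proof of Theorem \ref{move}}

Put
$$h=\lceil1/\eps\rceil+1,\quad q=\lceil h/\eps\rceil+2,\quad \sigma=hq^2,\quad r=\lceil\log_2(1/\eps)\rceil.$$
Let $n_0=2r\sigma+3$. Given $n_{j-1}$, choose an even $p_j\ge n_{j-1}+\sigma$, and let $n_j$ be given by Lemma \ref{fold} for $\eps,h,p_j$. We prove the following by induction on $j\le r$.
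\begin{quote}
Suppose $U\subseteq V(P)-\{s,x\}$ contains $n_j$ threads, and $P[U]$ has weight at most $2^{j-r}$ and at most $1+(r-j)\sigma$ components. Then some $s$--$t$ path has weight at least $1-5\eps$.
\end{quote}
The case $j=r$, with $U=V(P)-\{s,x\}$, is the theorem. The case $j=0$ follows from Lemma \ref{rotate}.

Let $j\ge1$ and $p=p_j$. Take an $h$-fold using only $n_j$ threads in $U$. At each $v_i$, consider the pass which does not contain $J_i$. At most one of these $h$ passes ends at $s$. So one of them, from $v_i$ to $u_{i'}$ say, has weight at most $\eps$. Delete its edges and interior vertices. Then join $x$ to $v_i$, and $u_{i'}$ to $t$, along the retired threads in F1) and F2).

We obtain an $s$--$t$ path $F_0$ and at most $h$ cycles, all disjoint and of total weight at least $1-3\eps$. Each component contains a pass. That pass starts at some $v_a$, or at $x$, which is now joined to $v_i$. So each component contains some $J_a$. Hence we can mark $p$ vertices in each component so that all marked vertices lie on distinct threads.

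We absorb the cycles into $F_0$ one at a time. Suppose first that a set $S$ of at most $\sigma$ vertices separates $F_0$ from the cycles in $G-\{x,t\}$. Each side contains at least $p-\sigma\ge n_{j-1}$ of our threads. Let $U'$ be the part of $U$ on the side where $P[U]$ has less weight. Then $P[U']$ has at most half the weight of $P[U]$, and at most $\sigma$ more components. So we are done by induction.

Otherwise Menger's theorem gives more than $q^2$ disjoint paths in $G-\{x,t\}$ from $F_0$ to a single cycle $Z$, with no interior vertex in any component. Partition the vertices of each of $F_0$ and $Z$ into at most $q$ subpaths, each of weight at most $\eps/h$ and with at most $p/2$ marked vertices. Two of the connecting paths join the same two subpaths. Add them, and delete the portions of those subpaths between their ends. This merges $Z$ into $F_0$, loses weight at most $2\eps/h$, and retains at least $p$ marked vertices, of which we keep $p$ marked.

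After at most $h$ mergers we have an $s$--$t$ path of weight at least $1-5\eps$. \qed

\section{The feet of fans on a longest cycle}\label{sec-feet}

By the maximality of $C$, a path with distinct ends $z,z'$ on $C$ and interior outside $C$ has length at most $d_C(z,z')$. We use this to show that the feet of fans from a path cannot cluster.

\begin{lemma}\label{spread}
There is an absolute constant $K_0$ with the following property. Let $E$ be a path in $G-C$, and fix a $k$-fan to $C$ from each $u\in V(E)$. We can discard at most $K_0$ paths from each fan so that, for every interval $J$ of $C$,
$$\sum_{u\in V(E)}\max\{n_u(J)-1,0\}\le23|J|,$$
where $n_u(J)$ is the number of remaining feet of $u$ in $J$.
\end{lemma}

\begin{proof}
The {\bf exit} of a fan path is its last vertex on $E$. On each side of $u$, discard the $K(1/2)$ paths whose exits are farthest from $u$, or all of them if there are fewer.

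Suppose a remaining path has exit $y$ with $d_E(u,y)\ge2$. Apply Theorem \ref{move} to $E[y,u]$ with unit weights, taking $T$ to be the part of $E$ beyond $y$. Close the resulting path along $T$. We obtain a cycle $Z$ in $G-C$ with $|Z|\ge d_E(u,y)/2$. It contains $y$, and vertices of $E$ on both sides of $y$.

Call an interval of $C$ {\bf wide} if two disjoint $E$--$C$ paths end in it. Let $I$ be an interval with $g$ vertices which is not wide. By Menger's theorem, one vertex $\beta$ meets every $E$--$C$ path ending in $I$. So $n_u(I)\le1$ for $u\ne\beta$, and therefore $\sum_u\max\{n_u(I)-1,0\}\le g$.

Suppose also that adding the next vertex to $I$ gives a wide interval $I'$. Let $Q_1,Q_2$ be disjoint $E$--$C$ paths from $y_1,y_2$ to $I'$. Consider a remaining fan path from $u$ to $I$, with exit $y$. Follow it from $y$, switching to $Q_1$ or $Q_2$ when it first meets one of them. This gives an $E$--$C$ path from $y$ to $I'$ which is disjoint from some $Q_i$. (A similar switch is used in \cite{Gut}.) Hence $d_E(y,y_i)\le g$.

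If $d_E(u,y)\ge2$, extend $Q_i$ along $E$, avoiding $y$, to a vertex of the cycle $Z$. We get two disjoint $Z$--$C$ paths ending in $I'$, so $|Z|/2\le g$. Thus $d_E(u,y)\le4g$ in all cases, and $u$ is within distance $5g$ of $y_1$ or $y_2$. There are at most $22g$ such vertices $u$. So $\sum_un_u(I)\le23g$.

Finally, partition $J$ greedily into maximal intervals which are not wide. Apply the second bound to all but the last of them, and the first bound to the last.
\end{proof}

Taking $J$ to contain all of $V(C)$ gives $(k-K_0-1)|E|\le23c$. Hence:

\begin{corollary}\label{short}
Every path in $G-C$ has at most $24\ell$ vertices.
\end{corollary}

\section{Separating paths outside the cycle}

We shall reroute two paths at once, and must keep them apart. In a graph $H$, say that $u$ is {\bf $K$-tied} to a set $Y\not\ni u$ if there is a weak fan of $K$ paths from $u$ to $Y$.

\begin{lemma}\label{sides}
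Whenever $u$ is not $K$-tied to $Y$, we can choose a set $U(u,Y)$, containing $u$ and disjoint from $Y$, so that the following hold.
\begin{itemize}
\item[i)] Among any paths of $H$ which start at $u$ and are otherwise disjoint, fewer than $K$ leave $U(u,Y)$.
\item[ii)] If $u\in X$ and $v\in Y$, then $U(u,Y)$ and $U(v,X)$ are disjoint whenever both are defined.
\end{itemize}
\end{lemma}

\begin{proof}
Subdivide every edge, and write $\partial A$ for the set of neighbours of $A$ outside $A$. Choose $A\ni u$ with $A\cup\partial A$ disjoint from $Y$, so that $|\partial A|$ is minimum and, subject to this, $A$ is minimal. Put $U(u,Y)=A\cap V(H)$. By Menger's theorem $|\partial A|<K$, which gives i).

Let $B$ be the set chosen for $(v,X)$. Put $A'=A-(B\cup\partial B)$ and $B'=B-(A\cup\partial A)$. Then $u\in A'$ and $v\in B'$. Also $\partial A'\subseteq(\partial A-B)\cup(A\cap\partial B)$, and symmetrically for $B'$. So $|\partial A'|+|\partial B'|\le|\partial A|+|\partial B|$. By the choice of $A$ and $B$, we have $A'=A$.
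\end{proof}

The next observation is a standard consequence of the convexity of binomial coefficients.

\begin{observation}\label{dense}
For all $\rho>0$ and $j$ there are $r$ and $\gamma>0$ such that, among any $r$ subsets of a finite set, each of density at least $\rho$, some $j$ have an intersection of density at least $\gamma$.
\end{observation}

\begin{lemma}\label{indep}
Let $\eps>0$ and $\tau=\lceil\eps\ell\rceil$. There is $K_1=K_1(\eps)$ such that, for all $\theta>0$ and $r$, there is $N=N(\eps,\theta,r)$ with the following property. Given $N$ disjoint paths in $G-C$, each with at most $2\ell$ vertices, we can choose $r$ of them, and in each a possibly empty subpath with fewer than $\tau$ vertices, called its window. For any two chosen paths $X$ and $Y$, at most $\theta\tau$ vertices of $X$ outside its window are $K_1$-tied to $Y$ in $G-C$.
\end{lemma}

\begin{proof}
Fix an even $j>48/\eps$. Put $K_1=K\bigl(\frac1{2j(j+1)}\bigr)+1$ and $\delta=\eps\theta/(20r)$. For a vertex $u$ on one of the paths, let $B(u)$ be the set of other paths to which it is $K_1$-tied. Call $u$ {\bf busy} if $|B(u)|\ge\delta N$.

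We claim that, if $N$ is large, fewer than $N/2$ of the paths $X$ have busy vertices $p,q$ with $|X[p,q]|\ge\tau$. Here $p=q$ is allowed. Suppose not, and apply Observation \ref{dense} to the sets $B(p)\times B(q)$. We find $j$ such subpaths $X_i[p_i,q_i]$ for which $\bigcap_iB(p_i)$ and $\bigcap_iB(q_i)$ each have at least $K_1$ members. A set of fewer than $K_1$ vertices misses one of these members. So it cannot separate two of the $p_i$, or two of the $q_i$, in $G-C$.

Give the vertices of these subpaths weight one, and let $\omega\ge j\tau$ be the total. Join the subpaths into a cycle by $j$ new vertices of weight $\omega$, adjacent respectively to the pairs $q_1q_2,\ p_2p_3,\ q_3q_4,\dots,p_jp_1$.

Now delete the new vertices one at a time. Each time, close the resulting path by an edge if its ends are adjacent, and otherwise by Menger's theorem and Corollary \ref{cor-move} ii). Each closing loses weight at most $\omega/(2j)$, so the remaining new vertices stay on the cycle. We finish with a cycle in $G-C$ having at least $\omega/2>24\ell$ vertices. This contradicts Corollary \ref{short} and proves the claim.

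So at least $N/2$ paths $X$ have a window containing all their busy vertices. Since $|X|\le2\tau/\eps$, there are at most $2\delta N/(\eps\theta)=N/(10r)$ paths $Y$ to which more than $\theta\tau$ other vertices of $X$ are tied. Tur\'an's theorem now gives the required $r$ paths.
\end{proof}

\section{Exchanging two paths for two intervals}\label{sec-exch}

We use the following exchange, called a {\bf crossing}. Let $z_1,z_2,z_1',z_2'$ be distinct and occur in this order on $C$. Suppose that disjoint paths with interiors outside $C$ join $z_1$ to $z_1'$ and $z_2$ to $z_2'$. Add them to $C$, and remove the intervals from $z_1$ to $z_2$ and from $z_1'$ to $z_2'$. The result is a cycle. So the two intervals are together at least as long as the two paths.

\begin{lemma}\label{even}
For every $0<\eps\le10^{-3}$ there is $N$ with the following property. Among any $N$ disjoint paths $X$ in $G-C$ with $0.9\ell\le\|X\|\le2\ell$, there is one which has, within distance $3\eps\ell$ of each end, a vertex with a $k$-fan to $C$ in which $(1-5\eps)k$ feet are pairwise at distance at least
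$$2\|X\|-(1+28\eps)\ell.$$
\end{lemma}

\begin{proof}
Put $\tau=\lceil\eps\ell\rceil$ and $M=47/\eps^2$. Partition $V(C)$ into intervals, called {\bf cells}, with $\max\{1,\lfloor\eps\tau/23\rfloor\}$ vertices each, except that one may be smaller. There are at most $Mk$ cells, each of length at most $\eps\ell$.

{\it Pieces and gaps.} A {\bf piece} is a path $E$ in $G-C$ with $\tau$ vertices, together with fans reduced as in Lemma \ref{spread}. For every cell $J$,
\begin{equation}\label{excess}
\frac1\tau\sum_{u\in V(E)}\max\{n_u(J)-1,0\}\le\eps .
\end{equation}
So the average $\mu(J)$ of $n_u(J)$ over $u$ is at most $1+\eps$. Let $A(E)$ be the set of cells with $\mu(J)\ge\eps/M$. Then
\begin{equation}\label{mass}
\sum_{J\in A(E)}\mu(J)\ge(1-2\eps)k,\qquad |A(E)|\ge(1-3\eps)k .
\end{equation}

A {\bf gap} of $E$ is an ordered pair of cyclically consecutive cells of $A(E)$. Its length is measured forward between their first vertices. Call the $\lceil\eps k\rceil$ shortest gaps {\bf short}, and let $g(E)$ be their greatest length. The lengths of all gaps sum to $k\ell$, so $g(E)\le(1+5\eps)\ell$.

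At most $2M^2k$ ordered pairs of cells can therefore be short gaps. By Observation \ref{dense}, there are $r$ and $\gamma>0$, depending only on $\eps$, with the following property. Among any $r$ pairs of pieces there are two, $(E,E')$ and $(F,F')$, and $\gamma k^2$ pairs of gaps whose first member is short for both $E$ and $F$, and whose second member is short for both $E'$ and $F'$.

Choose $\theta>0$ with $3\theta(M/\eps)^2\le\gamma/4$, and apply Lemma \ref{indep}. In each of the $r$ paths, choose a piece avoiding the window among the first $3\tau-2$ vertices, and another among the last $3\tau-2$. Their vertices are within distance $3\eps\ell$ of the ends. Let $X$, with pieces $E,E'$, and $Y$, with pieces $F,F'$, be two paths sharing $\gamma k^2$ pairs of gaps as above. We may assume $\|X\|\le\|Y\|$.

{\it Rerouting $X$ and $Y$.} Apply Lemma \ref{sides} in $G-C$ with $K=K_1$. Let $T_X$ be the union of $V(X)$ and the sets $U(u,Y)$, over all $u$ in $E\cup E'$ not tied to $Y$. Define $T_Y$ symmetrically. These two sets are disjoint.

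Consider the quadruples $(u,z,u',z')$, where $z$ is a foot of $u\in V(E)$ and $z'$ is a foot of $u'\in V(E')$. Suppose that neither $u$ nor $u'$ is tied to $Y$. Then all but $K_1$ paths of each of their fans lie in $T_X$, apart from their feet. Apply Corollary \ref{cor-move} i) to $X[u',u]$ to move the end $u$ to $z$. Apply it again to move the end $u'$ to $z'$. This succeeds for all but boundedly many $z$ and, given $z$, for all but boundedly many $z'$.

So all but $3\theta\tau^2k^2$ quadruples give a path from $z$ to $z'$, with interior in $T_X$, of length at least $\|X\|-10\eps\ell$. A pair of cells in $A(E)\times A(E')$ accounts for at least $(\eps\tau/M)^2$ quadruples. Hence all but $\gamma k^2/4$ of these pairs are joined by such a path. The same holds for $Y$.

A shared pair of gaps is determined by its two first cells, and also by its two second cells. Only $O(k)$ such pairs span intersecting intervals of $C$. So some shared pair spans disjoint intervals, has its first cells joined through $T_X$, and has its second cells joined through $T_Y$. A crossing gives
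$$g(E)+g(E')+2\eps\ell\ge\|X\|+\|Y\|-20\eps\ell.$$
It follows that $g(E)\ge2\|X\|-(1+27\eps)\ell\ge0.7\ell$, and likewise for $E'$.

{\it Choosing the vertex.} We now have $|A(E)|\le1.5k$. By (\ref{excess}) and (\ref{mass}), some $u\in V(E)$ has feet in at least $(1-4\eps)k$ cells of $A(E)$. Ignore the fewer than $\eps k$ cells which begin a gap of length less than $g(E)$, and take one foot from each of the rest. These feet are pairwise at distance at least $g(E)-\eps\ell$. The same argument applies to $E'$.
\end{proof}

Since $C$ has length $k\ell$, the path given by the lemma satisfies $\|X\|\le(1+17\eps)\ell$. Longer paths can be truncated, so we obtain:

\begin{corollary}\label{few}
For every $\eta>0$ there is $N$ such that $G-C$ does not contain $N$ disjoint paths $X$ with $\|X\|\ge(1+\eta)\ell$.
\end{corollary}

\section{Completing the proof of Theorem \ref{main}}\label{sec-end}

Suppose the theorem is false. Then there is a sequence of $k$-connected graphs $G$, with longest cycles $C$ and $D$, such that $W=V(C)\cap V(D)$ has size $m$ and $k-m\to\infty$. Asymptotic notation refers to this sequence. The cycles are not Hamiltonian, and the preceding results apply to both of them. By Corollary \ref{short}, $m\ge3$.

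The components of $C-W$ are the {\bf red segments}, and those of $D-W$ are the {\bf blue segments}. The {\bf poles} of a segment are the two vertices of $W$ next to it on its cycle. A segment $X$ is {\bf typical} if $0.99\ell\le\|X\|\le1.01\ell$.

The set $W$ divides $D$ into $m$ intervals. Each has length at most $25\ell$, and for fixed $\eta>0$ all but $O(1)$ have length at most $(1+\eta)\ell$. If $m_0$ of them are shorter than $0.99\ell$, then summing the lengths gives
$$k-m+0.01m_0\le\eta k+O(1).$$
As $\eta$ is arbitrary, $m=k-o(k)$ and there are $k-o(k)$ typical blue segments. The same holds for red segments.

Apply Lemma \ref{even} with $\eps=10^{-4}$. All but $O(1)$ typical blue segments have a vertex within distance $0.01\ell$ of each end, with a $k$-fan to $C$ in which $0.99k$ feet are pairwise at distance at least $0.97\ell$. Fix these vertices and fans, and call the vertices {\bf ports}. Below we use Theorem \ref{move} and its corollary with $\eps=1/200$, and put $K=K(1/200)$. Each application to a typical segment loses at most $0.01\ell$ of its vertices.

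\subsection{Good segments}

\begin{lemma}\label{good}
All but $o(k)$ blue segments $X$ are typical, have ports, and have a set $T_X$ with $V(X)\subseteq T_X\subseteq V(G-C)$, such that
\begin{itemize}
\item[i)] the sets $T_X$ are disjoint, and $T_X$ meets no blue segment other than $X$;
\item[ii)] all but $O(1)$ paths of the fan at each port of $X$ lie in $T_X$, apart from their feet.
\end{itemize}
\end{lemma}

\begin{proof}
We grow disjoint connected subgraphs $B_X$ of $G-C$, one for each blue segment, starting with $B_X=X$. Some vertices will be declared {\bf anchors}. Let $Z$ be the current set of vertices which have been so declared twice.

Consider the segments $X$ with ports in turn. Suppose that $B_X$ contains no anchor, and that a port of $X$ is $K$-tied in $G-C-Z$ to the union of the other $B_Y$. Theorem \ref{move} gives a path from the opposite end of $X$ to some $B_Y$, with at least $|X|-0.02\ell$ vertices before its last. Call this path the {\bf arm} of $X$. Declare its last vertex an anchor, add the rest to $B_X$, and say that $X$ is a child of $Y$. This relation defines a rooted forest, and each $B_Y$ is a union of at most two paths.

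Call a path $Q$ long if $\|Q\|\ge1.4\ell$. By Corollary \ref{few}, there are no $N$ disjoint long paths in $G-C$, for some constant $N$.

Call $Y$ rich if it has two children, or if it is typical and has a child. In the first case, two arms joined through $B_Y$ form a long path. In the second case, an arm can be continued through $B_Y$ and along at least half of $Y$ to form a long path. Rich segments whose depths in the forest have the same parity give disjoint paths. So there are fewer than $2N$ rich segments.

Also, no $Y$ has $8N$ children. Otherwise a path in $B_Y$ contains $2N$ distinct anchors, and pairing consecutive ones gives $N$ disjoint long paths. Hence the rich segments have $O(1)$ children in total, and $|Z|=O(1)$. Every other segment with a child is atypical and has just one child.

So all but $o(k)$ blue segments $X$ have ports, no arm and no anchor. Let $H=G-C-Z$, for the final $Z$, and let $Y_X$ be the set of vertices of $H$ on other blue segments. The ports $u,u'$ of such an $X$ are not $K$-tied to $Y_X$ in $H$, since otherwise $X$ would have received an arm. By Lemma \ref{sides}, we may take $T_X=V(X)\cup U(u,Y_X)\cup U(u',Y_X)$.
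\end{proof}

Call these segments {\bf good}. Let $X$ be good, with ends $x,x'$ and corresponding ports $u,u'$. A vertex $z$ of $C$ is a {\bf head} of $u$, and of $X$, if each of $x'$ and $u'$ is joined to $z$ by a path which lies in $T_X+z$ and contains at least $|X|-0.03\ell$ vertices of $X$. The pole next to $x$ is a head of $u$. By Corollary \ref{cor-move} i), so are all but $O(1)$ of the $k$ feet of $u$.

\subsection{The position of the heads}

\begin{lemma}\label{heads}
If $z\ne z'$ are heads of distinct good segments $X$ and $Y$, then $d_C(z,z')>0.6\ell$.
\end{lemma}

\begin{proof}
Suppose that $z'$ follows $z$ on $C$ at distance at most $0.6\ell$. Take the path from $z$ to the opposite port of $X$, and apply Corollary \ref{cor-move} i) at that port. We obtain a set $A$ of at least $0.98k$ vertices of $C$, pairwise at distance at least $0.97\ell$. Each is joined to $z$ through $T_X$ by a path of length at least $\|X\|-0.04\ell\ge0.95\ell$. Define $B$ similarly for $z'$ and $Y$.

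Say that $y\in A$ fails if the first vertex of $B$ strictly after $y$ is more than $1.2\ell$ ahead. The set $B$ divides $C$ into intervals, whose lengths $g$ satisfy
$$\sum(g-0.97\ell)\le(1-0.98\cdot0.97)k\ell\le0.05k\ell.$$
Regard each interval as containing its first vertex but not its last. It contains a failing vertex only if $g>1.2\ell$, and then it contains at most
$$1+\frac{g-1.2\ell}{0.97\ell}\le\frac{g-0.97\ell}{0.23\ell}$$
of them. So fewer than $0.22k$ vertices fail.

Hence there are $y\in A$ and $y'\in B$ such that the interval from $y$ to $y'$ has positive length at most $1.2\ell$ and avoids the interval from $z$ to $z'$. A crossing removes length at most $1.8\ell$ and adds length at least $1.9\ell$, a contradiction.
\end{proof}

Call a vertex of $W$ {\bf clean} if it is a pole of two typical red segments and of two good blue segments. All but $o(k)$ vertices of $W$ are clean.

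A red segment with two clean poles contains no head. Indeed, each of its vertices is within distance $0.6\ell$ of a pole, and that pole is a head of two good segments. The other $o(k)$ red segments can be covered by $o(k)$ intervals of length at most $0.6\ell$. By Lemma \ref{heads}, each of these intervals contains at most one head, or contains heads of only one segment.

Thus there is a set $Z^*\subseteq V(C)-W$ of size $o(k)$ such that all but $o(k)$ good segments have all their heads in $W\cup Z^*$. Call these segments {\bf very good}. Each port has at least $k-O(1)$ heads and $k-m\to\infty$, so we have the following.

\begin{observation}\label{last}
The heads of each port of a very good segment include all but $o(k)$ vertices of $W$, and at least one vertex of $Z^*$.
\end{observation}

\subsection{A longer cycle}

Let $H$ be the $4$-regular multigraph on $W$ whose edges are the intervals into which $W$ divides $C$ and $D$. Call a vertex of $W$ {\bf safe} if every vertex within distance two of it in $H$ is clean and is a pole of two very good segments. There are $k-o(k)$ safe vertices.

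Orient $D$. For each safe vertex $w'$, let $X$ be the blue segment preceding it, with poles $w$ and $w'$. Choose a head $z\in Z^*$ of the port of $X$ nearer to $w'$. There is a path from $w$ to $z$, with interior in $T_X$, of length at least $\|X\|-0.03\ell$.

Since $|Z^*|=o(k)$, two safe vertices $w_1',w_2'$ at distance at least four in $H$ receive the same head $z$. Let $X_i$ and $w_i$ be the corresponding segments and poles. Delete $X_1$ and $X_2$ from $D$, and add the paths from $w_1$ and $w_2$ to $z$. As $z\notin V(D)$, we get a path from $w_1'$ to $w_2'$ of length at least $c-0.06\ell$.

For $i=1,2$, choose a red segment with poles $w_i'$ and $b_i\ne w_i$. Both poles are clean, so this segment is typical and avoids $z$. For $i=1$ and then $i=2$, add it to the path, with the edges to its poles, and delete the edge of the path at $b_i$ on the side of $w_i'$. The vertices $b_1,b_2$ are at distance at least two in $H$, and neither is a pole of $X_1$ or $X_2$.

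The result is a path $\Pi$ of length at least $c+1.92\ell-2$. It begins with a very good segment $X_3$ and ends with a very good segment $X_4$, and $X_1,\dots,X_4$ are distinct. Every other blue segment, together with its poles, is a subpath of $\Pi$.

By Observation \ref{last}, we can choose a typical blue segment $X_5$ among these, with poles $y'$ and $y$ in this order on $\Pi$, such that
\begin{itemize}
\item $y$ is a head of the port of $X_3$ nearer the start of $\Pi$, and
\item $y'$ is a head of the port of $X_4$ nearer the finish of $\Pi$.
\end{itemize}
Replace $X_3$ by the path in $T_{X_3}+y$ from its inner end to $y$. Replace $X_4$ by the path in $T_{X_4}+y'$ from its inner end to $y'$. Delete $X_5$. By Lemma \ref{good} i), the result is a cycle. Each replacement increases the length by at least $1-0.03\ell$, so this cycle has length at least
$$c+1.92\ell-0.06\ell-1.01\ell>c.$$
This contradiction proves Theorem \ref{main}. \qed

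\end{document}
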